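\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rmk}[prop]{Remark}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\pf}[1]{\noindent{\bf #1.}\ }

\title{Riemannian manifolds of bounded geometry and finite asymptotic dimension are leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A connected Riemannian manifold with bounded geometry and finite asymptotic dimension is isometric to a leaf of a foliation of a closed manifold. The leaves are smooth and vary continuously, and the codimension is linear in the dimension and the asymptotic dimension. One foliation contains all the manifolds that satisfy the same bounds. Among manifolds of bounded geometry, this covers those of polynomial growth, the Gromov hyperbolic ones, and all planar surfaces. It follows that in higher codimension leaves need not have the bounded homology property, which answers a question of Schweitzer. By known examples, the theorem fails in codimension one and for $C^1$ foliations.

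\medskip
\noindent{\bf keywords:} geometry of leaves, realization problem, bounded geometry, asymptotic dimension, bounded homology property
\end{abstract}

CONTENTS

1. Introduction

2. Definitions and statements of results

3. Cells and their names

4. A sequence of smooth foliations

5. The limit foliation contains the given manifolds

6. Proof of the Finite Atlas Lemma

7. Closing up the ambient manifold

References.

\section{Introduction}

A leaf of a foliation of a closed manifold inherits a complete metric of bounded geometry, well defined up to bi-Lipschitz equivalence. The realization problem asks which manifolds arise in this way. It goes back to Sondow \cite{So} for the diffeomorphism type and to Phillips and Sullivan \cite{PS} for the metric. In codimension one, Cantwell and Conlon \cite{CC} realized every open surface up to diffeomorphism, while Ghys \cite{Gh} and Inaba, Nishimori, Takamura and Tsuchiya \cite{INTT} found manifolds of higher dimension that cannot be realized.

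For the Riemannian problem the general theorems have been negative. Attie and Hurder \cite{AH} used an entropy to construct metrics of bounded geometry that do not occur on leaves of $C^1$ foliations in any codimension, and Zeghib \cite{Z} found such a metric on the plane. Schweitzer \cite{Sc1,Sc2} showed that inserting large balloons in any open manifold of dimension at least two prevents it from being quasi-isometric to a leaf in codimension one, even if the foliation is only transversely continuous. Schmidt \cite{Sm} gave further examples of this kind. In dimension at least three Schweitzer's obstruction is the \emph{bounded homology property}, and he asks in \cite[Section 4]{Sc2} whether leaves of higher codimension must also have it.

On the positive side, \'Alvarez L\'opez and Barral Lij\'o \cite{AB1,AB2} proved that every connected manifold of bounded geometry is isometric to a leaf of a compact foliated \emph{space}, whose transversals can be taken totally disconnected. To replace that space by a manifold one has to extend the holonomy from a Cantor set to an open subset of a Euclidean space, in such a way that the relations imposed by small contractible loops still hold. Clark and Hurder \cite{CH} carried this out for certain solenoids over tori. We solve the extension problem under one hypothesis on the coarse geometry, which allows the topology and the metric to vary without any pattern.

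\begin{thm}\label{main}
Let $L$ be a connected Riemannian $n$-manifold with bounded geometry and asymptotic dimension at most $d<\infty$. Then there are a closed smooth manifold $M$, a $C^{\infty,0}$ foliation of $M$ of codimension $4n+20d+21$, and a leafwise metric, such that one leaf is isometric to $L$.

In particular, for every smooth Riemannian metric on $M$ there is a bi-Lipschitz diffeomorphism from $L$ onto that leaf.
\end{thm}

Here $C^{\infty,0}$ means that the leaves are smooth and vary continuously with all their derivatives. So the foliation is of the transversely continuous kind studied in \cite{Sc2}, and $L$ is quasi-isometric to a leaf in the sense used there.

Two features of the statement cannot be improved. The codimension cannot be one, since Schweitzer's balloon metrics on $\R^n$ can have finite asymptotic dimension. The foliation cannot be made $C^1$, since Zeghib's example, like every plane \cite{FP}, has finite asymptotic dimension. We have not tried to optimize the codimension, and we make no claim about manifolds of infinite asymptotic dimension.

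Here is the idea of the proof. For each $k$ we divide $L$ into cells of level $k$ and of $d+1$ colors, with sizes growing rapidly with $k$. Each cell receives one of finitely many \emph{names}, which records its surroundings. A point of $V=(\R^2)^{d+1}$ can store one name of each color, and the transversal is $V\times V$. When a leaf approaches a cell of level $k$, the name of that cell is written in one copy of $V$. It is computed from the names of level $k+1$, which are stored at a much smaller scale in the other copy. The names of level $k+2$ are stored at a still smaller scale in the first copy, and so on. Leaves that carry inconsistent names run off the ambient manifold, which at this stage is open. Each level contributes a smooth modification of the foliation. The modifications converge because a name is never rewritten at a place where it is being read. A separate construction then makes the ambient manifold closed.

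Successive modification at shrinking scales is the method of Anosov and Katok \cite{AK}, of the Denjoy--Rees technique \cite{BCL}, and of \cite{CH}. Assigning one coordinate to each color recalls Dranishnikov's embeddings in products of trees \cite{Dr}.

Section \ref{defs} contains the definitions and the remaining statements. The open foliated manifold is built in Sections \ref{cells}--\ref{limit}, using a lemma proved in Section \ref{atlaspf}, and it is closed up in Section \ref{closing}.

\section{Definitions and statements of results}\label{defs}

\begin{defn}
A Riemannian manifold has {\bf bounded geometry} if its injectivity radius is positive and its curvature tensor and each of its covariant derivatives are bounded. A family has {\bf uniformly bounded geometry} if these bounds can be chosen the same for all its members.
\end{defn}

\begin{defn}{\rm (Gromov \cite{Gr}; see \cite{BD}.)}
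A metric space has {\bf asymptotic dimension at most $d$} if for every $r>0$ it has a partition into sets of diameter at most some $D(r)<\infty$, colored with the colors $0,\dots,d$, such that distinct sets of the same color are at distance greater than $r$. This holds {\bf uniformly} for a family if one function $D$ serves for all its members.
\end{defn}

This property is invariant under coarse quasi-isometry and passes to subspaces.

\begin{defn}
A foliation of a smooth manifold is {\bf $C^{\infty,0}$} if it has an atlas of foliated charts $(u,t)\mapsto\varphi(u,t)$ in which each plaque $\varphi(\cdot,t)$ is a smooth immersion and all derivatives of $\varphi$ in $u$ are continuous in $(u,t)$. A {\bf leafwise metric} is a Riemannian metric on the leaves whose coefficients in these charts are continuous in $(u,t)$, together with all their derivatives in $u$.
\end{defn}

A smooth ambient metric induces a leafwise metric, and on a closed manifold any two leafwise metrics are uniformly equivalent. This gives the last sentence of Theorem \ref{main}. The rest is a special case of the following statement.

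\begin{thm}\label{family}
Consider a family of connected Riemannian $n$-manifolds with uniformly bounded geometry and with asymptotic dimension at most $d$ uniformly. There is one $C^{\infty,0}$ foliation of codimension $4n+20d+21$ of a closed manifold, with one leafwise metric, such that every member of the family is isometric to a leaf.
\end{thm}

The family may be uncountable, and its members may be compact. Theorem \ref{family} follows by combining the next two results, with $m=n+4(d+1)$.

\begin{thm}\label{open}
For a family as in Theorem \ref{family} there are a smooth manifold $U$, a $C^{\infty,0}$ foliation $\F$ of $U$ of codimension $4(d+1)$ with a leafwise metric, and a compact saturated set $C\subset U$, such that every member of the family is isometric to a leaf contained in $C$.
\end{thm}

\begin{thm}\label{close}
Let $\F$ be a $C^{\infty,0}$ foliation with a leafwise metric on a smooth $m$-manifold $U$, and let $C\subset U$ be compact and saturated. Then there is a closed manifold of dimension $5m+1$, with a $C^{\infty,0}$ foliation and a leafwise metric, in which every leaf of $C$ occurs isometrically as a leaf.
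\end{thm}

We record some consequences.

\begin{cor}
A connected Riemannian manifold $L$ of bounded geometry is isometric to a leaf of a $C^{\infty,0}$ foliation of a closed manifold in each of the following cases:
\begin{enumerate}
\item the volumes of all balls of radius $r$ are bounded by one polynomial in $r$, as happens when the Ricci curvature is nonnegative;
\item $L$ is Gromov hyperbolic;
\item $L$ is homeomorphic to an open subset of the plane;
\item $L$ is a regular cover of a closed manifold, and the deck group has finite asymptotic dimension.
\end{enumerate}
Moreover, all Riemannian planes with given bounds on their geometry are leaves of a single foliation.
\end{cor}

\pf{Proof} The asymptotic dimension is finite by \cite{Bo,P} in case 1 and by \cite{R} in case 2. In case 3 it is at most three, uniformly, by \cite{FP}. In case 4, $L$ is coarsely quasi-isometric to the deck group. \qed

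\begin{cor}
For each $n\ge3$ some $C^{\infty,0}$ foliation of a closed manifold has a leaf that is diffeomorphic to $\R^n$ and does not have the bounded homology property.
\end{cor}

\pf{Proof} Insert round balloons of radii $\rho_j\to\infty$ at points $x_j$ of Euclidean space, as in \cite[Section 4]{Sc2}, with $|x_j-x_l|\ge\rho_j+\rho_l$ for $j\ne l$. It is shown there that the result fails the bounded homology property. The necks are formed in a uniform way, so the geometry is bounded. The manifold is coarsely quasi-isometric to the subset $(\R^n\times0)\cup\bigcup_j(\{x_j\}\times S_j)$ of $\R^{2n+1}$, where $S_j\subset\R^{n+1}$ is a sphere of radius $\rho_j$ through $0$. Its asymptotic dimension is therefore at most $2n+1$, and Theorem \ref{main} applies. \qed

\begin{rmk}\rm
In \cite{Sc2} bounded geometry involves only the injectivity radius and the sectional curvature. Such a metric is uniformly equivalent to one whose curvature has bounded derivatives of all orders \cite{Sh}, and the injectivity radius stays positive \cite{CGT}. So the bi-Lipschitz conclusion of Theorem \ref{main} holds under that weaker definition as well.
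\end{rmk}

\section{Cells and their names}\label{cells}

In Sections \ref{cells}--\ref{atlaspf}, $(L,g)$ is the disjoint union of the members of the family, and all bounds are uniform over $L$. We multiply $g$ by a large constant, so that there are normal coordinates $e_p$ on every ball $B(p,30)$ in which $g$, $g^{-1}$ and the coordinate changes have bounded derivatives of each order. The constant is removed from the leafwise metric at the end. Let $\B(r)\subset\R^n$ be the open ball of radius $r$ about $0$. The following lemma is proved in Section \ref{atlaspf}.

\begin{lem}\label{atlas}{\bf (Finite Atlas Lemma.)}
There are a $1$-separated set $X\subset L$, a labelling of $X$ by finitely many labels, and charts $\kappa_p:O_p\to\B(4)$ for $p\in X$, such that:
\begin{enumerate}
\item the balls $B(p,1)$ cover $L$, $B(p,2)\subset O_p\subset B(p,5)$, and $\kappa_p(B(p,1))\subset\B(2)$;
\item distinct points with the same label are at distance greater than $50$;
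\item the coefficient matrices $g_p$ of $g$ in these charts, their inverses, and the maps $\kappa_q\kappa_p^{-1}$ have bounded derivatives of each order, including order zero;
\item only finitely many different maps, with their domains, occur among the $\kappa_q\kappa_p^{-1}$.
\end{enumerate}
\end{lem}

Make $X$ a graph by joining $p\neq q$ when $O_p\cap O_q\ne\emptyset$, and write $\dist$ for the graph distance. The components of $X$ are uniformly coarsely quasi-isometric to those of $L$. A vertex and its neighbors all have different labels. Hence an edge path is determined by its first vertex and its word of labels, and we have the following principle.

\medskip\noindent{\bf Rigidity.} Two label-preserving graph maps from a connected subgraph of $X$ to $X$ coincide if they agree at one vertex.\medskip

Choose a smooth $\omega\ge0$ on $\R^n$ that is positive exactly on $\B(3)$. The functions $\psi_p=\omega\circ\kappa_p/\sum_q\omega\circ\kappa_q$ form a partition of unity with bounded derivatives. Let $K_p\subset O_p$ be the support of $\psi_p$. The interiors of these compact sets cover $L$. For $S\subset X$ put $[S]=\bigcup_{p\in S}K_p$.

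Mark one vertex in each component of $X$. For each $j\ge0$ use the Arzel\`a--Ascoli theorem to choose a function $\mu_j$ on $X$, with finitely many values, such that
\begin{equation}\label{mu}
\mu_j(p)=\mu_j(q)\quad\Longrightarrow\quad\|g_p-g_q\|_{C^j}<2^{-j}.
\end{equation}

\medskip\noindent{\bf Cells.} Put $r_0=2$. Given $r_k$, partition $X$ into nonempty sets, the \emph{$k$-cells}, of diameter at most some integer $D_k\ge r_k$. Color them with $0,\dots,d$ so that distinct $k$-cells of the same color are at distance greater than $2r_k+2$. Then put
$$r_{k+1}=D_k+r_k+3.$$
This is the only place where the asymptotic dimension is used. We write $i(S)$ for the color of a cell $S$, and we choose a base vertex in every cell.

\medskip\noindent{\bf Names.} Put $R_k=100(D_1+\dots+D_{k+1})$. The \emph{name} of a $k$-cell is the isomorphism class of the pointed subgraph of $X$ spanned by the ball of radius $R_k$ about its base vertex. Isomorphisms are required to preserve:
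\begin{itemize}
\item the labels, the map $\kappa_q\kappa_p^{-1}$ on each edge, and the property of being marked;
\item the functions $\mu_j$ for $j\le k$;
\item the traces of the $j$-cells for $j\le k+1$, with their colors and base vertices.
\end{itemize}
For each $k$ there are finitely many names. If the $k$-cells $S,S'$ have the same name, the isomorphism between their balls is unique by rigidity. It induces a diffeomorphism between the corresponding unions of charts, equal to the identity in coordinates. We denote both maps by $h_{S'S}$ and call them \emph{maps of level $k$}. By the choice of $R_k$, a map $h=h_{S'S}$ of level $k$ has the following properties.
\begin{description}
\item[(N1)] For $j\le k+1$, $h$ maps each $j$-cell within distance $10D_{k+1}$ of $S$ onto a $j$-cell of the same color, respecting base vertices. It preserves distances and shortest paths between vertices of such cells.
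\item[(N2)] For $j<k$, $h$ preserves the name of each $j$-cell within distance $10D_k$ of $S$.
\end{description}
Write $x\sim_kx'$ if $x\in[S]$ and $x'=h_{S'S}(x)$ for some $k$-cells $S,S'$ with the same name.

Represent the names of level $k$ by distinct points of the unit circle in $\R^2$, and let $a(S)$ be the point representing the name of $S$. Choose $0<\sigma_k<1/10$ so that these points are more than $4\sigma_k$ apart. Let $\Delta(S)$ be the open disk of radius $\sigma_k$ about $a(S)$.

Let $V=(\R^2)^{d+1}$, with points $y=(y^0,\dots,y^d)$ and norm $|y|=\max|y^i|$. We say that $y$ \emph{names} $S$ if $y^{i(S)}\in\Delta(S)$. Two cells of the same level and color that are named by $y$ have the same name.

\begin{defn}
A pair $(x,y)\in L\times V$ is {\bf $k$-admissible} if $y$ names every $k$-cell $S$ with $x\in[S]$.
\end{defn}

This is an open condition, since the sets $[S]$ are closed and locally finite.

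\begin{lem}\label{transfer}
Let $x\in[S]$ and $x'=h(x)$, where $h=h_{S'S}$ has level $k$. Suppose either that $j<k$, or that $j\in\{k,k+1\}$ and $(x,y)$, $(x',y)$ are both $j$-admissible for some $y$. Then for every $j$-cell $T$ with $x\in[T]$, the cell $h(T)$ has the name of $T$, and $h=h_{h(T)T}$ on every chart containing $x$. In particular $x\sim_jx'$.
\end{lem}

\pf{Proof} We have $\dist(T,S)\le1$. In the first case the names agree by (N2). In the second case $y$ names both $T$ and $h(T)$, which have the same color by (N1). The maps $h$ and $h_{h(T)T}$ are defined on the ball of radius $D_j+1$ about the base vertex of $T$ and agree at its center, so rigidity applies. \qed

For a $k$-cell $T$ let $\theta_T=\sum_{\dist(q,T)\le r_k}\psi_q$. On $O_p$ this function equals $1$ if $\dist(p,T)\le r_k-1$, and it vanishes if $\dist(p,T)>r_k+1$. So on each chart at most one $k$-cell of each color has $\theta_T\not\equiv0$. Define $u_k:L\to V$ by
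$$u_k^i(x)=\sum_{i(T)=i}\theta_T(x)\,a(T),$$
where $T$ runs over $k$-cells. If $x\in[T]$, then $u_k^{i(T)}(x)=a(T)$.

The next proposition gives the rule by which names of level $k$ are computed from names of level $k+1$. Its last part says that if the output of the rule is admissible, then so is the input, at a point with the same surroundings.

\begin{prop}\label{rule}
There are smooth maps $v_k:L\times V\to V$ with these properties.
\begin{description}
\item[(V1)] $|v_k|\le1$, and the derivatives of $v_k$ of each order are bounded in the charts.
\item[(V2)] If $x\in[S]$ and $h=h_{S'S}$ has level $k$, then $v_j(h(\cdot),w)=v_j(\cdot,w)$ on every chart containing $x$, for all $j\le k$ and all $w$.
\item[(V3)] For each $k$ and each vertex $p$ there is a set $I$ of colors such that, for $x\in O_p$:
\begin{enumerate}
\item[(a)] $v_k(x,w)$ depends only on $x$ and the $w^i$ with $i\in I$;
\item[(b)] for $i\in I$, $u_{k+1}^i(x)$ and $v_{k+1}^i(x,w)$ do not depend on $x$;
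\item[(c)] $v_k(x,w)=u_k(x)$ if $|w^i-u^i_{k+1}(x)|\le\sigma_{k+1}/2$ for all $i\in I$.
\end{enumerate}
\item[(V4)] If $(x,y)$ is $k$-admissible and $|y-v_k(x,w)|<\sigma_k$, then there is $\tilde x$ with $x\sim_k\tilde x$ such that $(\tilde x,y)$ is $k$-admissible and $(\tilde x,w)$ is $(k+1)$-admissible.
\end{description}
\end{prop}

\pf{Proof} A \emph{parent} of a $k$-cell $T$ is a $(k+1)$-cell $P$ with $\dist(P,T)\le1$. There is at least one parent, and at most one of each color. For each parent $P$ take the lexicographically first word of labels of a shortest path from the base vertex of $P$ to that of $T$. The \emph{position} $\pi(T)$ consists of the color of $T$ together with the color and the word of each parent. There are finitely many positions, and they satisfy:
\begin{description}
\item[(P1)] If $T,T^*$ have the same position, and have parents $P,P^*$ with the same color and name, then $T,T^*$ have the same name.
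\item[(P2)] A map $h_{S'S}$ of level $k$ preserves the position of each $k$-cell within distance $3D_k$ of $S$.
\end{description}
For (P1), $h_{P^*P}$ sends the base vertex of $T$ to that of $T^*$, because the words agree. Now apply (N2). Statement (P2) follows from (N1), applied to the map and to its inverse.

Let $\beta:\R^2\to[0,1]$ be smooth, equal to $1$ on the closed disk of radius $\sigma_{k+1}/2$ about $0$, and supported in the open disk of radius $\sigma_{k+1}$. For a position $\pi$ set
$$f_\pi(w)=\sum_T\ \prod_{P\text{ parent of }T}\beta\bigl(w^{i(P)}-a(P)\bigr)\cdot a(T).$$
The sum contains one $k$-cell $T$ of position $\pi$ for each list of names of parents that occurs. By (P1) it does not matter which one is chosen. At most one term is nonzero at any $w$. Thus a nonzero value $f_\pi(w)$ has the form $\tau\,a(T^*)$, where $0<\tau\le1$, $T^*$ has position $\pi$, and $w$ names all parents of $T^*$. Define
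$$v_k^i(x,w)=\sum_{i(T)=i}\theta_T(x)\,f_{\pi(T)}(w).$$

Property (V1) is clear. For $j=k$, (V2) follows from (P2), since only cells within distance $r_k+2$ of $S$ contribute. For $j<k$, Lemma \ref{transfer} lets us replace $h$ by a map of level $j$.

For (V3), let $I$ be the set of colors of the $(k+1)$-cells $P$ with $\dist(p,P)\le r_{k+1}-1$. For these cells $\theta_P=1$ on $O_p$. This gives (b), with $u_{k+1}^{i(P)}=a(P)$ on $O_p$. If a $k$-cell $T$ contributes to $v_k$ on $O_p$, then each parent $P$ of $T$ satisfies
$$\dist(p,P)\le(r_k+1)+D_k+1=r_{k+1}-1.$$
This gives (a). Under the hypothesis of (c) it also gives $f_{\pi(T)}(w)=a(T)$, and (c) follows.

It remains to prove (V4). Let $T$ be any $k$-cell with $x\in[T]$. Then $v_k^{i(T)}(x,w)=f_{\pi(T)}(w)$, and the hypotheses give $|f_{\pi(T)}(w)-a(T)|<2\sigma_k$. So $f_{\pi(T)}(w)=\tau\,a(T^*)$ as above, with $\tau>1-2\sigma_k$, and $|a(T^*)-a(T)|<4\sigma_k$. Hence $T^*$ has both the position and the name of $T$, and $w$ names its parents.

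Fix one such cell $T_0$, and put $h=h_{T_0^*T_0}$ and $\tilde x=h(x)$. Every $(k+1)$-cell $P$ with $\tilde x\in[P]$ is a parent of $T_0^*$, so $(\tilde x,w)$ is $(k+1)$-admissible. Fix one such $P$. A $k$-cell $T'$ with $\tilde x\in[T']$ is of the form $h(T)$ with $x\in[T]$. By (P2) it has the position of $T$, and hence that of $T^*$. Now $P$ is a parent of $T'$, and $w$ names both $P$ and the parent of $T^*$ of the same color. By (P1), $T'$ has the name of $T^*$, which is that of $T$. Since $y$ names $T$, it names $T'$. \qed

\section{A sequence of smooth foliations}\label{sequence}

\noindent{\bf The manifold $U$.} Let
$$\A=\{(x,y,z)\in L\times V\times V:\ (x,y)\text{ is $0$-admissible}\}.$$
Identify points $(x,y,z)$ and $(x',y,z)$ of $\A$ when $x\sim_0x'$. By Lemma \ref{transfer}, the relation can be tested with any $0$-cell $S$ such that $x\in[S]$. Since $h_{S''S'}h_{S'S}=h_{S''S}$, it is an equivalence relation. Let $U$ be the quotient. We write $[x,\zeta]$ for the class of $(x,\zeta)$, where $\zeta=(y,z)\in V^2$.

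\begin{lem}
$U$ is a smooth manifold of dimension $n+4(d+1)$. The map $\A\to U$ is a local diffeomorphism, injective on the part of $\A$ over each $K_p$.
\end{lem}

\pf{Proof} Let $S$ be the $0$-cell containing $p$. If $x$ and $h_{S'S}(x)$ both lie in $K_p$, then $[S']$ meets $[S]$. The two cells have the same color, so $S'=S$ and the two points are equal. Over $\Int K_p$ the identifications are given by the diffeomorphisms $h_{S'S}\times{\rm id}$, each on an open set. Hence the quotient map is open and provides a smooth atlas.

The relation is closed. Indeed, suppose $(x_l,\zeta_l)$ and $(x_l',\zeta_l)$ are equivalent and converge in $\A$ to $(x,\zeta)$ and $(x',\zeta)$, with $x\in\Int K_p$. Then $x'_l=h_{S_l'S}(x_l)$ for large $l$. By local finiteness $S'_l=S'$ along a subsequence, so $x'=h_{S'S}(x)$. Thus $U$ is Hausdorff.

Finally, choose one $1$-cell of each name, and let $L_0$ be the union of the corresponding sets $[P]$. It is compact. By Lemma \ref{transfer} every point of $U$ has a representative over $L_0$, so $U$ is second countable. \qed

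\noindent{\bf Coordinates of level $k$.} Fix positive numbers
\begin{equation}\label{delta1}
\tfrac12\ge\delta_0\ge\delta_1\ge\cdots,\qquad 8\delta_{k+1}<\sigma_k.
\end{equation}
One more condition on them will be imposed in (\ref{delta2}). For $(x,y,z)\in L\times V^2$ put $(y_0,z_0)=(y,z)$ and
\begin{equation}\label{rec}
y_{k+1}=z_k/\delta_k,\qquad z_{k+1}=y_k-v_k(x,y_{k+1}).
\end{equation}
For fixed $x$ the map $(y,z)\mapsto(y_k,z_k)$ is a diffeomorphism of $V^2$. Its inverse $E_k(x;\cdot,\cdot)$ is the identity for $k=0$ and satisfies
\begin{equation}\label{E}
E_{k+1}(x;b,c)=E_k\bigl(x;\,c+v_k(x,b),\,\delta_kb\bigr).
\end{equation}
By (V1), the derivatives of $E_k$ of each positive order are bounded. Note that $E_k$ involves only $\delta_0,\dots,\delta_{k-1}$.

Let $Q_0=V^2$, and $Q_k=\{|y|<5,\ |z|<\sigma_{k-1}\}$ for $k\ge1$. Call $(x,y,z)$ \emph{$k$-good} if, for all $j\le k$, $(x,y_j)$ is $j$-admissible and $(y_j,z_j)\in Q_j$. This is an open condition. Let $N_k\subset U$ be the open set of points that have a $k$-good representative. Then $U=N_0\supset N_1\supset\cdots$.

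\begin{lem}\label{good}
\begin{enumerate}
\item If $(x,\zeta)$ and $(x',\zeta)$ are $k$-good and represent the same point, then $x\sim_kx'$. Consequently, evaluation on $k$-good representatives defines smooth maps $y_k,z_k:N_k\to V$ and $v_k:N_k\times V\to V$.
\item Define $y_{k+1},z_{k+1}$ on $N_k$ by {\rm(\ref{rec})}. Then $N_{k+1}$ is the set of all points of $N_k$ at which $(y_{k+1},z_{k+1})\in Q_{k+1}$.
\item If $K\subset Q_k$ is compact, then $\{m\in N_k:(y_k,z_k)(m)\in K\}$ is closed in $U$.
\end{enumerate}
\end{lem}

\pf{Proof} (1) For $k=0$ this is the definition of $U$. If both representatives are $(k+1)$-good, then $x\sim_kx'$ by induction. By (V2) they give the same $y_{k+1}$, and Lemma \ref{transfer} with $j=k+1$ gives $x\sim_{k+1}x'$. The second assertion follows from (V2).

(2) One inclusion is clear. Conversely, let $(x,\zeta)$ be $k$-good with $(y_{k+1},z_{k+1})\in Q_{k+1}$. Then $|y_k-v_k(x,y_{k+1})|<\sigma_k$, so (V4) provides a point $\tilde x$. By (V2), $(\tilde x,\zeta)$ has the same coordinates $(y_j,z_j)$ as $(x,\zeta)$ for $j\le k+1$. It is admissible at levels $k$ and $k+1$ by (V4), and at lower levels by Lemma \ref{transfer}. Also $x\sim_0\tilde x$. So it is a $(k+1)$-good representative of the same point.

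(3) This is trivial for $k=0$. By (2), the set in question at level $k+1$ is closed in $N_k$. On it $|y_k|\le2$ and $|z_k|\le5\delta_k$, and these inequalities define a compact subset of $Q_k$. Now use induction. \qed

\noindent{\bf The foliations $\F_k$.} We construct smooth $n$-dimensional foliations $\F_k$ of $U$, transverse to the local fibers $\{x\}\times V^2$, such that
\begin{equation}\label{levels}
\text{on $N_k$, the foliation $\F_k$ is defined by the submersion $(y_k,z_k)$.}
\end{equation}
This determines $\F_0$.

Choose smooth functions $\chi_0,\chi_1:[0,\infty)\to[0,1]$ such that $\chi_0=1$ on $[0,2]$, $\chi_0=0$ on $[3,\infty)$, $\chi_1=1$ on $[0,3]$, and $\chi_1=0$ on $[4,\infty)$. For $a\in\R^2$ let ${\rm Fl}_a$ be the time-one map of the vector field $t\mapsto\chi_0(|t|)\,a$ on $\R^2$. It is the identity where $|t|\ge3$, and ${\rm Fl}_a(t)=t+a$ if $|t|,|a|\le1$. Let $\eta(y)=\prod_i\chi_1(|y^i|)$. For $v,w\in V$ define $\Psi_{v,w}:V\to V$ by
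$$\Psi_{v,w}(y)^i={\rm Fl}_{\eta(y)\eta(w/2)v^i}(y^i).$$
This map preserves $\eta$, so it is a diffeomorphism with inverse $\Psi_{-v,w}$. It fixes $y$ if $|y|\ge4$ or $|w|\ge8$.

Given $\F_k$, define $\F_{k+1}$ on $N_k$ by the submersion
\begin{equation}\label{new}
m\longmapsto\bigl(\Psi_{v_k(m,w),w}^{-1}(y_k),\ z_k\bigr),\qquad w=z_k/\delta_k.
\end{equation}
It restricts to a local diffeomorphism on each fiber. It agrees with $(y_k,z_k)$ outside the set $\{|y_k|\le4,\ |z_k|\le8\delta_k\}$, which is closed in $U$ by Lemma \ref{good}(3). So we may put $\F_{k+1}=\F_k$ off that set, and we obtain a smooth foliation of $U$. On $N_{k+1}$ we have $|w|<5$, $|z_{k+1}|<1$ and $y_k=z_{k+1}+v_k(m,w)$. There (\ref{new}) equals $(z_{k+1},\delta_ky_{k+1})$, which verifies (\ref{levels}) for $k+1$.

\medskip
In what follows $O$ is a connected open subset of some $\Int K_p$, and $S$ is the $0$-cell containing $p$. For $x\in O$, every representative of a point $[x,\zeta]$ has the form $(h_{S'S}(x),\zeta)$. A \emph{section of $\F_k$ over $O$} is a smooth map $O\to V^2$ whose graph lies in $\A$ and projects into a leaf of $\F_k$. It is determined by its value at one point.

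A good representative need not stay good along a section. The next lemma says that it still gives the right formulas.

\begin{lem}\label{formula}
Let $h=h_{S'S}$, let $f:O\to Q_k$ be continuous with relatively compact image in $Q_k$, and put $\gamma(x)=E_k(h(x);f(x))$. Suppose that the graph of $\gamma$ lies in $\A$ and that $(h(x_0),\gamma(x_0))$ is $k$-good for some $x_0\in O$. Then for all $x\in O$ the point $m(x)=[x,\gamma(x)]$ lies in $N_k$, and
$$(y_k,z_k)(m(x))=f(x),\qquad v_k(m(x),\cdot)=v_k(h(x),\cdot).$$
\end{lem}

\pf{Proof} If $m(x)\in N_k$, choose a $k$-good representative $(h'(x),\gamma(x))$, and consider the functions $v_j(h'(\cdot),\cdot)$, $j\le k$, on $O_p\times V$. They do not depend on the choice. Indeed, if $h''$ is another choice, Lemma \ref{good}(1) gives a map of level $k$ taking $h'(x)$ to $h''(x)$. Charts with the same label are disjoint, so this map takes $h'(p)$ to $h''(p)$, and (V2) applies. Since goodness is open, these functions are locally constant as $x$ varies in $m^{-1}(N_k)$.

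Let $J$ be the set of $x\in m^{-1}(N_k)$ for which they equal $v_j(h(\cdot),\cdot)$. It contains $x_0$, it is open, and it is closed in $m^{-1}(N_k)$. The conclusions hold on $J$. By Lemma \ref{good}(3) the closure of $m(J)$ then lies in $N_k$. So $J$ is closed in $O$, and $J=O$. \qed

In particular, let $\gamma$ be a section of $\F_k$ over $O$, and suppose that $(h(x_0),\gamma(x_0))$ is $k$-good with coordinates $(y_k,z_k)=(b,c)$. Then
\begin{equation}\label{section}
\gamma(x)=E_k(h(x);b,c)\qquad\text{for all }x\in O.
\end{equation}
To see this, consider the open set where the graph of the right side lies in $\A$, and let $O'$ be its component containing $x_0$. On $O'$ the right side is a section, by Lemma \ref{formula}, so it equals $\gamma$. By continuity this persists on the closure of $O'$ in $O$. Since the graph of $\gamma$ lies in $\A$, it follows that $O'=O$.

\section{The limit foliation contains the given manifolds}\label{limit}

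In this section we prove Theorem \ref{open}. The main point is the following estimate, in which norms are taken in the chart $\kappa_p$.

\begin{lem}\label{estimate}
For $k\ge1$ there is a constant $C_{k-1}$, independent of $\delta_{k-1},\delta_k,\dots$, with the following property. Let $\gamma$ be a section of $\F_k$ over $O$, and let $x_0\in O$. Then there is a smooth map $\gamma':O\to V^2$ with
$$\gamma'(x_0)=\gamma(x_0),\qquad\|\gamma'-\gamma\|_{C^k}\le C_{k-1}\delta_{k-1},$$
which is a section of $\F_{k+1}$ provided its graph lies in $\A$.
\end{lem}

\pf{Proof} By (\ref{levels}) and Lemma \ref{good}(3), $N_k$ is a union of leaves of $\F_k$. So if $[x_0,\gamma(x_0)]\notin N_k$, the whole section avoids $N_k$ and we take $\gamma'=\gamma$.

Otherwise $\gamma$ has the form (\ref{section}). Put $w=c/\delta_k$ and
$$b'(x)=\Psi_{v_k(h(x),w),w}\,\Psi^{-1}_{v_k(h(x_0),w),w}(b),\qquad\gamma'(x)=E_k(h(x);b'(x),c).$$
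Then $|b'(x)|\le\max(|b|,3)<5$. If the graph of $\gamma'$ lies in $\A$, Lemma \ref{formula} shows that (\ref{new}) is constant on it, so $\gamma'$ is a section of $\F_{k+1}$.

Apply (V3) at level $k-1$ to the vertex $h(p)$, obtaining a set $I$ of colors. For $i\in I$ the function $v_k^i(h(\cdot),w)$ is constant, so $b'(x)^i=b^i$. On the other hand, $v_{k-1}(h(x),\cdot)$ depends only on the coordinates in $I$. Therefore
$$v_{k-1}(h(x),b'(x))=v_{k-1}(h(x),b).$$
By (\ref{E}) we get
\begin{align*}
\gamma(x)&=E_{k-1}\bigl(h(x);\ c+v_{k-1}(h(x),b),\ \delta_{k-1}b\bigr),\\
\gamma'(x)&=E_{k-1}\bigl(h(x);\ c+v_{k-1}(h(x),b),\ \delta_{k-1}b'(x)\bigr).
\end{align*}
These expressions differ only in the last argument. By (V1), the $C^k$ norms of $b'$ and of $v_{k-1}(h(\cdot),b)$ are bounded independently of $p,h,b,w$ and of all the $\delta_j$. The derivatives of $E_{k-1}$ of orders $1,\dots,k+1$ are bounded in terms of $\delta_0,\dots,\delta_{k-2}$. The estimate follows from the mean value theorem and the chain rule. \qed

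Enlarge $C_k$ so that it is also a Lipschitz constant for all the maps $E_k(x;\cdot,\cdot)$, with the maximum norm on $V^2$. It depends only on $\delta_0,\dots,\delta_{k-1}$. So we can choose the $\delta_k$ successively to satisfy both (\ref{delta1}) and
\begin{equation}\label{delta2}
C_k\delta_k\le2^{-k-1}.
\end{equation}

\pf{Proof of Theorem \ref{open}} \emph{Step 1: the limit foliation.} Let $(x_0,\zeta_0)\in\A$ with $x_0\in\Int K_p$. Choose $\varepsilon>0$ and a coordinate ball $O\subset\Int K_p$ about $x_0$ such that $O\times\{|\zeta-\zeta_0|<4\varepsilon\}\subset\A$. Choose $k_0\ge1$ with $\sum_{k\ge k_0}2^{-k}<\varepsilon/2$. Since $\F_{k_0}$ is smooth, we can shrink $O$ so that, for $x_1\in O$ and $|\zeta-\zeta_0|<3\varepsilon$, its section through $(x_1,\zeta)$ is defined on $O$ and stays within $\varepsilon/2$ of $\zeta$.

By Lemma \ref{estimate} and induction, for every $k\ge k_0$ the section $s_k(x_1,\zeta;\cdot)$ of $\F_k$ through $(x_1,\zeta)$ is defined on $O$ and stays within $\varepsilon$ of $\zeta$. Moreover $\|s_{k+1}-s_k\|_{C^k(O)}\le2^{-k}$. Each $s_k$ is smooth in all variables. Hence $s_k$ converges uniformly to a map $s(x_1,\zeta;x)$ that is continuous in all variables, together with all its derivatives in $x$. For $|\zeta-\zeta_0|<\varepsilon$ the identity
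$$s\bigl(x_1,s(x_0,\zeta;x_1);x\bigr)=s(x_0,\zeta;x)$$
holds, because it holds for each $s_k$. Taking $x=x_0$ shows that
$$(x,\zeta)\longmapsto[x,s(x_0,\zeta;x)],\qquad x\in O,\quad|\zeta-\zeta_0|<\varepsilon,$$
is injective. By invariance of domain it is a homeomorphism onto a neighborhood of $[x_0,\zeta_0]$. The identity also shows that the plaque through any point of this chart is the limit of the sections of $\F_k$ through that point. So these charts are compatible, and they define a $C^{\infty,0}$ foliation $\F$ of $U$.

\medskip\emph{Step 2: a map from $L$ to $U$.} Define maps $L\to V$ by
$$Y_k=u_k+\delta_{k+1}u_{k+2}+\delta_{k+1}\delta_{k+3}u_{k+4}+\cdots,\qquad Z_k=\delta_kY_{k+1}.$$
They are smooth, since the derivatives of the $u_k$ are bounded independently of $k$. We have
$$|Y_k|\le2,\qquad Y_k=u_k+Z_{k+1},\qquad|Z_{k+1}|\le\sigma_k/4.$$
By (V3c), $v_k(x,Y_{k+1}(x))=u_k(x)$. Hence the $(Y_k,Z_k)$ satisfy the recursion (\ref{rec}). Put $\varphi=(Y_0,Z_0)$. Then $(x,\varphi(x))$ is $k$-good for every $k$, with coordinates $(Y_k(x),Z_k(x))$. Define $\Phi:L\to U$ by $\Phi(x)=[x,\varphi(x)]$.

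The closure $C$ of $\Phi(L)$ is compact. Indeed, for each $x$ there is $x'\in L_0$ with $x\sim_1x'$, and $u_0(x')=u_0(x)$ by (N2). So $\Phi(L)$ lies in the image of the compact set
$$\{(x',y,z):\ x'\in L_0,\ |y-u_0(x')|\le\sigma_0/2,\ |z|\le1\}\subset\A.$$
By Lemma \ref{good}(3), $C\subset N_k$ for all $k$.

The map $\Phi$ is injective on each component of $L$. For suppose that $x,x'$ lie in one component and $\Phi(x)=\Phi(x')$. Then $x\sim_kx'$ for every $k$, by Lemma \ref{good}(1). For large $k$ the corresponding map of level $k$ is defined at the marked vertex of the component and must fix it. By rigidity the map is the identity, so $x=x'$.

\medskip\emph{Step 3: each component is mapped onto a leaf.} Consider a chart from Step 1 and a point $[x_1,\zeta]$ of $\Phi(L)$ in it. This point is $\Phi(x')$, where $x'=h(x_1)$ for a map $h=h_{S'S}$ of level $0$. Let $x\in O$. By (V3b) and (V3c) in the chart $O_{h(p)}$, we have $v_k(h(x),Y_{k+1}(x'))=u_k(h(x))$. So (\ref{section}) and (\ref{E}) give, for large $k$,
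$$s_{k+1}(x_1,\zeta;x)=E_k\bigl(h(x);\ u_k(h(x))+Z_{k+1}(x'),\ \delta_kY_{k+1}(x')\bigr).$$
The same expression with $h(x)$ in place of $x'$ equals $\varphi(h(x))$. The two differ by at most $4C_k\delta_k$, which tends to $0$. Hence $s(x_1,\zeta;x)=\varphi(h(x))$, and the plaque through our point is parametrized by $x\mapsto\Phi(h(x))$, $x\in O$.

Thus $\Phi$ is a local diffeomorphism into leaves, and the image of a component contains every plaque that it meets. By Step 2, $\Phi$ maps each component diffeomorphically onto a leaf. The closure $C$ is therefore saturated.

\medskip\emph{Step 4: the metric.} In a chart from Step 1, let $\Sigma$ be the set of $\zeta$ with $[x_0,\zeta]\in\Phi(L)$. For $\zeta\in\Sigma$ write $[x_0,\zeta]=\Phi(h(x_0))$ as in Step 3, and let $g_\zeta=h^*g$, a metric on $O$.

Let $\zeta_*$ lie in the closure of $\Sigma$ in the transversal of the chart, and fix $k$. Since $C\subset N_k$, the point $[x_0,\zeta_*]$ has a $k$-good representative $(h_*(x_0),\zeta_*)$. For $\zeta\in\Sigma$ near $\zeta_*$, both $(h_*(x_0),\zeta)$ and $(h(x_0),\zeta)$ are $k$-good representatives of $[x_0,\zeta]$. By Lemma \ref{good}(1), a map of level $k$ takes $h_*(p)$ to $h(p)$. It preserves $\mu_k$, so by (\ref{mu}) the metric $g_\zeta$ is within $2^{-k}$ of $(h_*)^*g$ in the $C^k$ norm.

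As $k$ is arbitrary, $g_\zeta$ does not depend on the choice of $h$, and $\zeta\mapsto g_\zeta$ extends continuously, for the $C^\infty$ topology, to the closure of $\Sigma$. Its values are positive definite by Lemma \ref{atlas}(3). By Dugundji's theorem \cite{Du}, a continuous map from a closed subset of a metric space to a convex subset of a locally convex space extends to the whole space with values in that convex set. This gives a leafwise metric on the chart that pulls back to $g$ under $\Phi$. We patch these metrics with a smooth partition of unity on $U$. Then $\Phi$ is an isometry from each component of $L$ onto a leaf in $C$. \qed

\section{Proof of the Finite Atlas Lemma}\label{atlaspf}

The argument is a variant of the one behind Cheeger's finiteness theorem \cite{Ch}.

\medskip\pf{Proof of Lemma \ref{atlas}} Let $X$ be a maximal $1$-separated set. Balls of radius $50$ contain a bounded number of its points, so it has a labelling by $1,\dots,\ell$ that satisfies (2). Fix radii $5=\rho_0>\rho_1>\dots>\rho_\ell=4$.

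By induction on the label we construct maps $\kappa_p:B(p,30)\to\R^n$ such that $\kappa_pe_p^{-1}$ has bounded derivatives of each order and is within $1/100$ of the identity in the $C^1$ norm. Such a map is an embedding whose image contains $\B(5)$. Put $O_p(\rho)=\kappa_p^{-1}(\B(\rho))$. We require that, for the points with label at most $j$, the charts $\kappa_p|O_p(\rho_j)$ have only finitely many different transition maps.

Suppose this is done for labels less than $j$, and let $p$ have label $j$. Consider the points $q$ with smaller label within distance $12$ of $p$. They have distinct labels. Let $P(p)\subset B(p,18)$ be the union of their sets $O_q(\rho_{j-1})$. As a manifold with an atlas indexed by labels, $P(p)$ is isomorphic to one of finitely many models $P$, by the inductive hypothesis.

On each model fix a compactly supported smooth function $\chi:P\to[0,1]$ that equals $1$ on all the smaller charts $O_q(\rho_j)$. The restrictions $e_p|P(p)$, viewed as maps on $P$, form a bounded subset of $C^\infty(P,\R^n)$. By the Arzel\`a--Ascoli theorem there is a finite set of smooth maps $P\to\R^n$ such that each $e_p$ is as close as we please, in the $C^1$ norm on the support of $\chi$, to a member $f_p$ of that set. Define
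$$\kappa_p=\chi f_p+(1-\chi)e_p,$$
with $\kappa_p=e_p$ off $P(p)$. For a sufficiently close approximation this map satisfies the required bounds.

For $q$ as above, the transition map from $O_q(\rho_j)$ to $O_p(\rho_j)$ is $f_p\kappa_q^{-1}$, restricted to the points of $\B(\rho_j)$ that it sends into $\B(\rho_j)$. There are finitely many possibilities for it and for its inverse. All other charts with label at most $j$ are disjoint from $O_p(\rho_j)$. Shrinking the earlier charts leaves finitely many transition maps among them. This completes the induction, and the charts $O_p=O_p(4)$ satisfy (1)--(4). \qed

\section{Closing up the ambient manifold}\label{closing}

To prove Theorem \ref{close} we slow the leaves to a halt in $U$ as they leave a neighborhood of $C$, while letting them move at full speed in an auxiliary closed manifold. In the limit they are replaced by their tangent planes, much as in Connes's tangent groupoid \cite{Co}.

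\medskip\pf{Proof of Theorem \ref{close}} Let $n=\dim\F$ and $N=2m$, and choose a smooth embedding $e:U\to\R^N$. Let $W_0\subset U$ be a compact $m$-dimensional submanifold with $C\subset\Int W_0$, and let $W\supset W_0$ be its double. The map $x\mapsto\xi(x)=de(T_x\F)$ from $W_0$ to the Grassmannian of $n$-planes in $\R^N$ is continuous. Extend it to $W$ by reflection. Choose a smooth function $\rho:W\to[0,1]$ that equals $1$ near $C$ and is supported in $\Int W_0$. Put $W^+=\{\rho>0\}$. Since $\rho\ge0$, we have $d\rho=0$ wherever $\rho=0$.

Let $G=\R^N\rtimes\R_{>0}$, with product $(v,t)(v',t')=(v+tv',tt')$. It is a closed subgroup of $H=(\R^N\times\R^N)\rtimes\R_{>0}$, where $t$ acts by $(v,v')\mapsto(tv,t^{-1}v')$. Identify the two factors $\R^N$ with the eigenspaces of the direct sum of $N$ copies of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. This exhibits a cocompact lattice $\Gamma=\mathbb Z^{2N}\rtimes\mathbb Z$ in $H$. The group $G$ acts locally freely, on the right, on the closed manifold $\Lambda=\Gamma\backslash H$. Let
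$$M=W\times\Lambda,$$
which has dimension $m+2N+1=5m+1$.

For $x\in W^+$ put $\alpha(x)=(e(x),\rho(x))\in G$. We partition $M$ into connected immersed $n$-manifolds by declaring the class of $(x,\lambda)$ to be
\begin{align*}
&\{(x',\lambda\,\alpha(x)^{-1}\alpha(x')):\ x'\text{ in the leaf of $\F|W^+$ through $x$}\}&&\text{if }\rho(x)>0,\\
&\{(x,\lambda\cdot(v,1)):\ v\in\xi(x)\}&&\text{if }\rho(x)=0.
\end{align*}
It suffices to cover $M$ by $C^{\infty,0}$ charts whose plaques are open subsets of classes. On $W^+\times\Lambda$ such charts exist, because there the partition is the image of $\F\times\{\text{points}\}$ under the diffeomorphism $(x,\lambda)\mapsto(x,\lambda\alpha(x))$.

Now let $\nu_0=(x_0,\lambda_0)$ with $\rho(x_0)=0$. Choose a linear map $\pr:\R^N\to\R^n$ that is injective on $\xi(x_0)$. For $x$ near $x_0$ and $u\in\B(1)$ we define $p(x,u)\in W$ and $A(x,u)\in G$. If $\rho(x)=0$, let
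\begin{equation}\label{flat}
p(x,u)=x,\qquad A(x,u)=\bigl((\pr|\xi(x))^{-1}u,\ 1\bigr).
\end{equation}
This covers all nearby $x$ unless $x_0$ is in the support of $\rho$. In that case $x_0\in\Int W_0$. Let $c_x(s)$ be the point of the plaque of $\F$ through $x$ with $\pr e(c_x(s))=\pr e(x)+s$. By the inverse function theorem it is defined for $x$ near $x_0$ and small $s$, and all its derivatives in $s$ are continuous in $(x,s)$. Set $p(x,u)=c_x(\rho(x)u)$ and
$$A(x,u)=\Bigl(\int_0^1D(e\circ c_x)(\tau\rho(x)u)\,u\,d\tau,\ \ 1+\int_0^1D(\rho\circ c_x)(\tau\rho(x)u)\,u\,d\tau\Bigr).$$
Where $\rho(x)=0$ this agrees with (\ref{flat}), because $d\rho=0$ there. The second component $t(x,u)$ of $A$ lies in $[1/2,2]$ for $x$ near $x_0$. Where $\rho(x)>0$ we have
$$A(x,u)=\Bigl(\frac{e(p(x,u))-e(x)}{\rho(x)},\ \frac{\rho(p(x,u))}{\rho(x)}\Bigr),$$
so $p(x,u)\in W^+$ and $A(x,u)=\alpha(x)^{-1}\alpha(p(x,u))$.

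For $\nu=(x,\lambda)$ put $\Theta(\nu,u)=(p(x,u),\lambda A(x,u))$. This map and all its derivatives in $u$ are continuous. For fixed $\nu$ it is an immersion onto an open subset of the class of $\nu$, and $\Theta(\nu,0)=\nu$. For small $u,u'$ it satisfies
\begin{equation}\label{comp}
\Theta(\Theta(\nu,u),u')=\Theta\bigl(\nu,\ u+t(x,u)u'\bigr).
\end{equation}
This is clear if $\rho(x)=0$. If $\rho(x)>0$, both sides lie in the class of $\nu$, over the point of the plaque at which $\pr e=\pr e(x)+\rho(x)u+\rho(p(x,u))u'$.

Choose a smooth map $q$ from a neighborhood of $\nu_0$ to $\R^n$ such that $q(\nu_0)=0$ and $u\mapsto q\Theta(\nu_0,u)$ has invertible derivative at $0$. There is a small $\varepsilon>0$ such that $u\mapsto q\Theta(\nu,u)$ is injective on $\B(5\varepsilon)$ for all $\nu$ near $\nu_0$. Let $\Sigma$ be a small neighborhood of $\nu_0$ in the submanifold $q^{-1}(0)$.

We claim that $\Theta$ is injective on $\Sigma\times\B(\varepsilon)$. Suppose $\Theta(\nu,u)=\Theta(\nu',u')$, and let $t,t'$ be the corresponding values of $t(\cdot,\cdot)$. By (\ref{comp}),
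$$\nu'=\Theta\bigl(\Theta(\nu',u'),-u'/t'\bigr)=\Theta(\nu,u''),\qquad u''=u-tu'/t'\in\B(5\varepsilon).$$
Since $q(\nu')=q(\nu)=0$, we get $u''=0$. So $\nu'=\nu$, and then $u'=u$. By invariance of domain $\Theta|\Sigma\times\B(\varepsilon)$ is a chart about $\nu_0$ of the required kind. Thus the classes are the leaves of a $C^{\infty,0}$ foliation of $M$.

The projection $W^+\times\Lambda\to W^+$ maps each of these leaves diffeomorphically onto a leaf of $\F|W^+$. Every leaf of $\F$ in $C$ is a leaf of $\F|W^+$. Pull back the given leafwise metric over a neighborhood of $C$, and patch it with any leafwise metric away from $C\times\Lambda$. Then every leaf of $C$ is isometric to a leaf in $M$. \qed

\begin{thebibliography}{INTT}
\bibitem[AB1]{AB1} J. A. \'Alvarez L\'opez and R. Barral Lij\'o, Bounded geometry and leaves, Math. Nachr. 290 (2017); arXiv:1504.06835.
\bibitem[AB2]{AB2} J. A. \'Alvarez L\'opez and R. Barral Lij\'o, Realization of manifolds as leaves using graph colorings, arXiv:2002.08662.
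\bibitem[AK]{AK} D. V. Anosov and A. B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, Trans. Moscow Math. Soc. 23 (1970).
\bibitem[AH]{AH} O. Attie and S. Hurder, Manifolds which cannot be leaves of foliations, Topology 35 (1996), 335--353.
\bibitem[BCL]{BCL} F. B\'eguin, S. Crovisier and F. Le Roux, Construction of curious minimal uniquely ergodic homeomorphisms on manifolds: the Denjoy--Rees technique, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 251--308.
\bibitem[BD]{BD} G. Bell and A. Dranishnikov, Asymptotic dimension, Topology Appl. 155 (2008), 1265--1296.
\bibitem[Bo]{Bo} M. Bonamy, N. Bousquet, L. Esperet, C. Groenland, C.-H. Liu, F. Pirot and A. Scott, Asymptotic dimension of minor-closed families and Assouad--Nagata dimension of surfaces, arXiv:2012.02435.
\bibitem[CC]{CC} J. Cantwell and L. Conlon, Every surface is a leaf, Topology 26 (1987), 265--285.
\bibitem[Ch]{Ch} J. Cheeger, Finiteness theorems for Riemannian manifolds, Amer. J. Math. 92 (1970), 61--74.
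\bibitem[CGT]{CGT} J. Cheeger, M. Gromov and M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, J. Differential Geom. 17 (1982), 15--53.
\bibitem[CH]{CH} A. Clark and S. Hurder, Embedding solenoids in foliations, Topology Appl. 158 (2011), 1249--1270.
\bibitem[Co]{Co} A. Connes, Noncommutative Geometry, Academic Press, 1994.
\bibitem[Dr]{Dr} A. Dranishnikov, On hypersphericity of manifolds with finite asymptotic dimension, Trans. Amer. Math. Soc. 355 (2003), 155--167.
\bibitem[Du]{Du} J. Dugundji, An extension of Tietze's theorem, Pacific J. Math. 1 (1951), 353--367.
\bibitem[FP]{FP} K. Fujiwara and P. Papasoglu, Asymptotic dimension of planes and planar graphs, Trans. Amer. Math. Soc. 374 (2021); arXiv:2002.01630.
\bibitem[Gh]{Gh} \'E. Ghys, Une vari\'et\'e qui n'est pas une feuille, Topology 24 (1985), 67--73.
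\bibitem[Gr]{Gr} M. Gromov, Asymptotic invariants of infinite groups, London Math. Soc. Lecture Note Ser. 182, 1993.
\bibitem[INTT]{INTT} T. Inaba, T. Nishimori, M. Takamura and N. Tsuchiya, Open manifolds which are non-realizable as leaves, Kodai Math. J. 8 (1985), 112--119.
\bibitem[P]{P} P. Papasoglu, Polynomial growth and asymptotic dimension, Israel J. Math. 255 (2023); arXiv:2107.01972.
\bibitem[PS]{PS} A. Phillips and D. Sullivan, Geometry of leaves, Topology 20 (1981), 209--218.
\bibitem[R]{R} J. Roe, Hyperbolic groups have finite asymptotic dimension, Proc. Amer. Math. Soc. 133 (2005), 2489--2490.
\bibitem[Sm]{Sm} R. Schmidt, Coarse homology of leaves, arXiv:1411.2951.
\bibitem[Sc1]{Sc1} P. A. Schweitzer, Surfaces not quasi-isometric to leaves of foliations of compact 3-manifolds, in: Analysis and Geometry in Foliated Manifolds, World Scientific, 1995.
\bibitem[Sc2]{Sc2} P. A. Schweitzer, Riemannian manifolds not quasi-isometric to leaves in codimension one foliations, Ann. Inst. Fourier 61 (2011), 1599--1631; arXiv:0911.4665.
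\bibitem[Sh]{Sh} W.-X. Shi, Deforming the metric on complete Riemannian manifolds, J. Differential Geom. 30 (1989), 223--301.
\bibitem[So]{So} J. Sondow, When is a manifold a leaf of some foliation?, Bull. Amer. Math. Soc. 81 (1975), 622--624.
\bibitem[Z]{Z} A. Zeghib, An example of a 2-dimensional no leaf, in: Geometric Study of Foliations (Tokyo, 1993), World Scientific, 1994.
\end{thebibliography}

\end{document}
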